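\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\RHom{\mathbf{R}Hom}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\coker{coker}
\DeclareMathOperator\HH{H}
\newcommand\Db{\mathbf{D}^{\mathrm{b}}}
\newcommand\catmod{\mathrm{mod}}
\newcommand\coh{\mathrm{coh}}
\newcommand\RR{\mathbf{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\cO{\mathcal{O}}
\newcommand\cE{\mathcal{E}}
\newcommand\tE{\widetilde{\mathcal{E}}}
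\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cV{\mathcal{V}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\sHom{\mathcal{H}\!\mathit{om}}
\newcommand\sEnd{\mathcal{E}\!\mathit{nd}}

\title[Embeddings of algebras in derived categories of $(d+1)$-folds]{Embeddings of algebras of global dimension $d$ in derived categories of $(d+1)$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Orlov realised the derived category of every finite-dimensional algebra of finite global dimension inside the derived category of a smooth projective variety, whose dimension grows with the size of the algebra. We show that if the global dimension is at most~$d$, with~$d\geq 2$, then one can use a rational variety of dimension~$d+1$ and an embedding which sends all modules to vector bundles. For such embeddings the bound~$d+1$ is optimal for every~$d$. In particular every acyclic quiver embeds in a threefold, and noncommutative projective $d$-spaces embed in commutative varieties of dimension~$d+1$.
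\end{abstract}

\subjclass[2020]{Primary 14F08, 16E35; Secondary 14J60, 16E10}

\maketitle

\section{Introduction}
\label{section:introduction}
Let~$k$ be an algebraically closed field of characteristic~$0$, and let~$A$ be a finite-dimensional $k$-algebra of finite global dimension. Orlov~\cite{orlov-gluing} proved that there is a smooth projective variety~$X$ with an admissible embedding
\begin{equation}
  \label{equation:embedding}
  \Db(\catmod/A)\hookrightarrow\Db(\coh/X).
\end{equation}
When the quiver of~$A$ has no oriented cycles he moreover arranged that modules are sent to vector bundles~\cite{orlov-quiver}. That construction uses one projective bundle for each vertex, so the dimension of~$X$ is governed by the size of~$A$.

It is natural to ask how small~$X$ can be. Curves are settled by Okawa~\cite{okawa}. For surfaces, Belmans and Raedschelders~\cite{belmans-raedschelders} showed that the anti-symmetrised Euler form~$\chi_A^-$ must have rank at most~$2$, which already excludes the path algebra~$k\mathsf{A}_4$. They also embedded several families of quivers in surfaces, and many more were found by Tevelev and Urz\'ua~\cite{tevelev-urzua}. We know of no published bound on~$\dim X$ which depends only on the global dimension, even for hereditary algebras.

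If one regards~$A$ as a noncommutative variety whose dimension is the global dimension, then our main result says that one extra dimension is enough.

\begin{theorem}(see theorem~\ref{theorem:main} below)
  \label{theorem:introduction}
  Let~$d\geq 2$ and let~$A$ be a finite-dimensional algebra of global dimension at most~$d$. Then there is an admissible embedding~\eqref{equation:embedding} in which~$X$ is a smooth projective rational variety of dimension~$d+1$, and every $A$-module is sent to a vector bundle.
\end{theorem}

The number of vertices, the number of arrows and the Loewy length play no role. Thus the restrictions found in~\cite{belmans-raedschelders} are special to surfaces: every acyclic quiver embeds in a threefold.

As stated, the theorem is optimal for every~$d\geq 2$ (proposition~\ref{proposition:optimal}). If one allows arbitrary varieties and arbitrary embeddings, then~$3$ is still the optimal bound in global dimensions~$1$ and~$2$. For~$d\geq 3$ the optimal bound is then~$d$ or~$d+1$, and we do not decide which.

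The proof starts from a vector bundle~$\cE$ on a surface with~$\End(\cE)=A$ but~$\Ext^1(\cE,\cE)\neq 0$. We show that by passing to a variety of one dimension more, the unwanted self-extensions can be moved up by one degree. The bimodules that appear are dual to the successive syzygies of the diagonal bimodule, so in degree~$d-1$ they are dual to a projective bimodule. A last step then removes them, provided that they have the right class in the Grothendieck group. On a surface this proviso conflicts with the obstruction of~\cite{belmans-raedschelders}, and we meet it by blowing up rational curves once the dimension has reached~$3$.

Some of the ingredients have earlier sources. Adding an exceptional object by means of a projective bundle, and carrying along an orthogonal line bundle, are ideas from~\cite{orlov-gluing,orlov-quiver}. The description of an algebra as the stabiliser of a set of subspaces goes back to Brenner~\cite{brenner}, and the use of extensions to remove~$\Ext^1$ on a rational surface is as in Hille--Perling~\cite{hille-perling}.

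Section~\ref{section:preliminaries} collects three lemmas on bimodules and vector bundles. The construction is carried out in section~\ref{section:construction}. Section~\ref{section:applications} contains applications, the lower bounds and some open questions.

\section{Preliminaries}
\label{section:preliminaries}
Varieties are irreducible, modules are finite-dimensional, and~$\catmod/A$ is the category of left modules. We write~$(-)^\vee$ for the dual of a vector space or a vector bundle, and~$\PP(\cV)$ for the space of rank one quotients of~$\cV$. We call a vector bundle \emph{positive} if it is globally generated and has no higher cohomology. Positive bundles are closed under extensions and direct summands.

Until theorem~\ref{theorem:main}, $A$ is a nonzero basic algebra of finite global dimension, with a complete set of primitive orthogonal idempotents~$e_1,\dotsc,e_n$. The indecomposable injective left modules are~$I_i=(e_iA)^\vee$, and~$A^\vee=\bigoplus_iI_i$. For left modules~$K,N$ the space~$\Hom_k(K,N)=N\otimes K^\vee$ is a bimodule. Since the Cartan matrix is unimodular, the classes
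\begin{equation}
  \epsilon_{ij}=[\Hom_k(I_i,I_j)]
\end{equation}
form a basis of the Grothendieck group of bimodules. We put~$\epsilon=\sum_{i,j}\epsilon_{ij}=[A^\vee\otimes A]$.

\begin{definition}
  A bimodule is \emph{standard} if it is a direct sum of bimodules~$\Hom_k(I_i,I_j)$. A bimodule~$M$ is an \emph{$m$-cosyzygy} if it is projective as a right module and there is an exact sequence of bimodules
  \begin{equation}
    \label{equation:cosyzygy}
    0\to A\to B^0\to\dotsb\to B^m\to M\to 0
  \end{equation}
  with all~$B^j$ standard.
\end{definition}

The value of the global dimension is used only in the following lemma.

\begin{lemma}
  \label{lemma:cosyzygy}
  Let~$M$ be an $m$-cosyzygy with~$[M]=\mu\epsilon$. If~$A$ has global dimension at most~$m+1$, then~$M\cong(A^\vee\otimes A)^{\oplus\mu}$.

  \begin{proof}
    All terms of~\eqref{equation:cosyzygy} are projective right modules. So the sequence remains exact under the duality~$(-)^*=\Hom_A(-,A)$ for right modules. This duality sends~$A^\vee\otimes A$ to the free bimodule~$A\otimes A$, and hence exchanges standard and projective bimodules. Therefore~$M^*$ is an $(m+1)$th syzygy of the bimodule~$A$. The projective dimension of this bimodule is the global dimension of~$A$ \cite[\S1.5]{happel}, so~$M^*$ is projective and~$M$ is standard. A standard bimodule is determined by its class.
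  \end{proof}
\end{lemma}

If~$Z$ is a left module and~$U$ is a vector space, then a $k$-linear map~$\psi\colon Z\to U$ induces an $A$-linear map
\begin{equation}
  \widehat{\psi}\colon Z\to A^\vee\otimes U=\Hom_k(A,U),\qquad\widehat{\psi}(z)(a)=\psi(az).
\end{equation}
It is the unique $A$-linear map whose evaluation at~$1$ is~$\psi$. If~$Z$ is a bimodule, $U$ is a right module and~$\psi$ is right linear, then~$\widehat{\psi}$ is a map of bimodules. We use the same notation for sheaves.

\begin{definition}
  An \emph{$A$-bundle} is a vector bundle~$\cE$ with an algebra map~$A\to\End(\cE)$ for which all fibres are injective left $A$-modules.
\end{definition}

Composition makes~$\Ext^j(\cE,\cZ)$ a right module for every~$\cZ$, and~$\Ext^j(\cE,\cE)$ a bimodule. We write~$\End(\cE)=A$ when the given algebra map is bijective. The cokernel of a fibrewise injective $A$-linear map of $A$-bundles is again an $A$-bundle.

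\begin{lemma}
  \label{lemma:cone}
  Let~$\cE$ be an $A$-bundle and~$\cL$ a line bundle on a smooth projective rational variety. Let~$m\geq 1$ and~$\varphi_1,\dotsc,\varphi_s\colon\cE\to\cL$. Assume that
  \begin{enumerate}
    \item the map~$(\varphi_l)_l\colon\cE\to\cL^{\oplus s}$ is fibrewise injective, and~$\RHom(\cL,\cE)=0$;
    \item $\End(\cE)=A$, and the~$\varphi_l$ form a basis of the right module~$\Hom(\cE,\cL)$;
    \item $\Ext^j(\cE,\cE)=\Ext^j(\cE,\cL)=0$ for~$j\neq 0,m$;
    \item with~$\psi_l=\varphi_l\circ-$, the map
      \begin{equation}
        \gamma=(\widehat{\psi}_l)_l\colon\Ext^m(\cE,\cE)\to(A^\vee\otimes\Ext^m(\cE,\cL))^{\oplus s}
      \end{equation}
      is injective.
  \end{enumerate}
  Put~$J=(A^\vee)^{\oplus s}$ and define the $A$-bundle~$\cE'$ by the exact sequence
  \begin{equation}
    \label{equation:cone}
    0\to\cE\xrightarrow{(\widehat{\varphi}_l)_l}J\otimes\cL\xrightarrow{\mathrm{pr}}\cE'\to 0,
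  \end{equation}
  with connecting morphism~$\delta\colon\cE'\to\cE[1]$. Then~$\End(\cE')=A$, we have~$\Ext^j(\cE',\cE')=0$ for~$j\neq 0,m+1$, and~$h\mapsto\mathrm{pr}\circ h\circ\delta$ induces an isomorphism of bimodules~$\coker\gamma\cong\Ext^{m+1}(\cE',\cE')$.

  \begin{proof}
    The sheaf~$\sEnd(\cE')$ is quasi-isomorphic to the complex of sheaves of bimodules
    \begin{equation}
      \sHom(J\otimes\cL,\cE)\to\sEnd(\cE)\oplus(\End_k(J)\otimes\cO)\to J\otimes\sHom(\cE,\cL)
    \end{equation}
    in degrees~$-1,0,1$. The first term has no cohomology. So~$\Ext^\bullet(\cE',\cE')$ fits in a long exact sequence with the maps
    \begin{equation}
      \Ext^j(\cE,\cE)\oplus(\End_k(J)\otimes\HH^j(\cO))\to J\otimes\Ext^j(\cE,\cL).
    \end{equation}
    By~(2) the map~$J^\vee=A^{\oplus s}\to\Hom(\cE,\cL)$ is bijective. Hence for~$j=0$ the summand~$\End_k(J)=J\otimes J^\vee$ maps isomorphically onto the target, and the kernel is~$A$. For~$j=m$ the map is~$\pm\gamma$, and for all other~$j$ both sides vanish.
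  \end{proof}
\end{lemma}

The next lemma replaces a projective bundle by a fibration of relative dimension one.

\begin{lemma}
  \label{lemma:section}
  Let~$\cV$ be a globally generated bundle of rank~$r\geq 3$ on a smooth projective rational variety~$Y$, and let~$\Sigma\subset\PP(\cV)$ be a closed subset of codimension greater than~$\dim Y+1$. The zero locus~$P\subset\PP(\cV)$ of~$r-2$ general sections of~$\cO(1)$ is a smooth rational variety of dimension~$\dim Y+1$ disjoint from~$\Sigma$. The projection~$p\colon P\to Y$ satisfies
  \begin{equation}
    \label{equation:pushforward}
    \RR p_*\cO_P=\cO_Y,\qquad\RR p_*\cO_P(-1)=0,\qquad\RR p_*\cO_P(1)=\cV/\cO_Y^{\oplus r-2}.
  \end{equation}

  \begin{proof}
    The system~$|\cO(1)|$ has no base points. So~$P$ is smooth of the expected dimension by Bertini's theorem, and it misses~$\Sigma$ because~$\dim\Sigma<r-2$. The Koszul resolution of~$\cO_P$ involves~$\cO(-j)$ for~$0\leq j\leq r-2$, and~$\cO(-j)$ has zero derived direct image for~$1\leq j\leq r-1$. This gives~\eqref{equation:pushforward}, so in particular~$P$ is connected. The generic fibre of~$p$ is a line, so~$P$ is rational.
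  \end{proof}
\end{lemma}

\section{Embedding finite-dimensional algebras into derived categories of rational varieties}
\label{section:construction}
In section~\ref{section:approximations} we formulate the induction hypothesis. We establish it on a surface in section~\ref{section:surface}, and we give the induction step and the proof of the main theorem in section~\ref{section:step}.

\subsection{Approximations}
\label{section:approximations}
Let~$m\geq 1$. Consider a smooth projective rational variety~$Y$ of dimension~$m+1$, with an $A$-bundle~$\cE$ and vector bundles~$\cG_1,\dotsc,\cG_n$. If~$m=1$ we also allow~$u$ pairwise disjoint smooth rational curves~$C\subset Y$, called \emph{marked}, each with a nonzero $A$-subbundle~$\cF_C\subset\cE|_C$. If~$m\geq 2$ we take~$u=0$. Put~$\cQ_C=\cE|_C/\cF_C$, define~$\Lambda$ by the exact sequence
\begin{equation}
  \label{equation:lambda}
  0\to\Lambda\to\sEnd(\cE)\to\bigoplus_C\sHom_C(\cF_C,\cQ_C)\to 0,
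\end{equation}
and consider the bimodules
\begin{equation}
  M=\HH^m(Y,\Lambda),\qquad\overline{M}=\Ext^m(\cE,\cE).
\end{equation}
Without marked curves we have~$\Lambda=\sEnd(\cE)$ and~$M=\overline{M}$.

\begin{definition}
  These data are an \emph{approximation of level~$m$} if the following hold.
  \begin{enumerate}[label=(A\arabic*)]
    \item\label{A1} We have~$\HH^0(\Lambda)=\End(\cE)=A$, and~$\Lambda$ and~$\sEnd(\cE)$ have no cohomology outside degrees~$0$ and~$m$. As right modules, $\overline{M}$ is projective and~$M\to\overline{M}$ is a split monomorphism.
    \item\label{A2} $M$ is an $m$-cosyzygy, and~$[M]=\mu\epsilon$ with~$\mu\geq u+2\rk\cE+m+2$.
    \item\label{A3} The bundles~$\cE$ and~$\cG_i$ are positive, and~$\RHom(\cE,\cO_Y)=0$.
    \item\label{A4} For each~$i$ there is~$g_i\in\Ext^{m-1}(\cE,\cG_i)e_i$ such that~$a\mapsto g_ia$ is an isomorphism~$e_iA\to\Ext^\bullet(\cE,\cG_i)$, and
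      \begin{equation}
        -\circ g_i\colon\Ext^1(\cG_i,\cE)\to\overline{M}e_i
      \end{equation}
      is surjective.
    \item\label{A5} There is an integer~$b$ such that for every marked curve~$C$ the bundle~$\cF_C$ is a sum of copies of~$\cO_C(b+1)$, the bundle~$\cQ_C$ is a sum of line bundles of degree at most~$b$, and~$\Ext^1(\cG_i,\cO_C(b))=0$ for all~$i$. Moreover there is a surjection~$\lambda_C\colon\cE\to\cO_C(b)$ with positive kernel.
  \end{enumerate}
\end{definition}

Here~$M$ is the bimodule that we want to remove, and the~$\cG_i$ will be used to cancel prescribed classes in it.

\begin{remark}
  The marked curves cannot be omitted. If~$m=1$ and~$u=0$, then~\ref{A1} and~\ref{A2} imply that the Euler form on the bundles~$e_i\cE$ differs from the Cartan matrix of~$A$ by a matrix of rank one. As the anti-symmetrised Euler form of a surface has rank at most~$2$ \cite[\S3.2]{belmans-raedschelders}, this forces~$\rk\chi_A^-\leq 4$.
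\end{remark}

\subsection{An approximation on a surface}
\label{section:surface}
Put~$w=3n$, $\nu=w+2$ and~$I=(A^\vee)^{\oplus\nu}$. Let~$v_1,\dotsc,v_\nu$ be the standard basis of the right module~$I^\vee=A^{\oplus\nu}$. On~$\PP^1\times\PP^1$ choose~$2n$ distinct curves~$C^0_{i,a}$ of the form~$\PP^1\times\{\mathrm{pt}\}$, where~$1\leq i\leq n$ and~$a\in\{1,w\}$. Decompose the sum of the first~$w+1$ copies of~$A^\vee$ in~$I$ as~$\bigoplus_{i,a}K_{i,a}$ with~$K_{i,a}\cong I_i^{\oplus a}$. For~$C^0=C^0_{i,a}$ we write~$K_C=K_{i,a}$.

Next we choose finitely many points~$y\in\PP^1\times\PP^1$, in distinct fibres of the first projection. Each comes with a proper direct summand~$K_y\subset I$, and we put~$N_y=I/K_y$. The points are of three types.
\begin{enumerate}[label=(\alph*)]
  \item\label{type-a} There is one point, on none of the curves, for each of the vectors
    \begin{equation}
      \label{equation:vectors}
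      v=v_le_i,\qquad v=v_1+v_l\quad(l\geq 2),\qquad v=v_1+v_2x,
    \end{equation}
    where~$x$ runs through a basis of~$A$. Here~$K_y$ is the annihilator of~$vA\subset I^\vee$.
  \item\label{type-b} There is one point on each curve~$C^0$, with~$K_y=K_C$.
  \item\label{type-c} For each~$j$ there are~$T$ points for which~$K_y$ is the kernel of the projection onto the summand~$I_j$ of the last copy of~$A^\vee$. Of these, $c_{i,a,j}$ lie on~$C^0_{i,a}$, and the others lie on none of the curves.
\end{enumerate}
The numbers~$T$ and~$c_{i,a,j}$ are chosen below. By construction, and for dimension reasons,
\begin{equation}
  \label{equation:position}
  K_C\subset K_y\text{ if }y\in C^0,\qquad K_y\not\subset K_C\text{ if }y\notin C^0.
\end{equation}

Let~$\rho\colon S\to\PP^1\times\PP^1$ be the blow-up in these points, with exceptional curves~$R_y$, and let~$q\colon S\to\PP^1$ be induced by the first projection. We mark the strict transforms~$C$ of the curves~$C^0$, so that~$u=2n$. Let~$\cH=\rho^*\cO(b+1,1)$, which has degree~$1$ on the fibres of~$q$ and degree~$b+1$ on the marked curves. Define~$\cE$ by
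\begin{equation}
  \label{equation:surface-bundle}
  0\to\cE\to I\otimes\cH\to\bigoplus_yN_y\otimes\cH|_{R_y}\to 0.
\end{equation}
After choosing an $A$-linear splitting~$I=K_y\oplus N_y$, we have
\begin{equation}
  \label{equation:local}
  \cE=(K_y\otimes\cH)\oplus(N_y\otimes\cH(-R_y))\quad\text{near }R_y.
\end{equation}
So~$\cE$ is an $A$-bundle, and by~\eqref{equation:position} the sheaf~$\cF_C=K_C\otimes\cH|_C$ is an $A$-subbundle of~$\cE|_C$.

\begin{proposition}
  \label{proposition:surface}
  For suitable~$T$, $c_{i,a,j}$, $b$ and~$\cG_i$, these data are an approximation of level~$1$.

  \begin{proof}
    The bundle~$\cF_C$ is a sum of copies of~$\cO_C(b+1)$. The sheaf~$\cQ_C$ embeds in~$(I/K_C)\otimes\cO_C(b+1)$, and the embedding vanishes at the point of~$C$ which lies over the point of type~\ref{type-b}. Hence all summands of~$\cQ_C$ have degree at most~$b$.

    \emph{Step 1: condition~\ref{A1}.} By~\eqref{equation:local}, near~$R_y$ the sheaf~$\sEnd(\cE)$ is a sum of copies of~$\cO$, $\cO(R_y)$ and~$\cO(-R_y)$, where the last occurs in the block from~$K_y$ to~$N_y$. Their derived direct images under~$\rho$ are~$\cO$, $\cO$ and the ideal sheaf of~$y$. So~$\RR\rho_*\sEnd(\cE)$ is the sheaf of $\End_k(I)$-valued functions which preserve~$K_y$ at each~$y$, and
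    \begin{equation}
      \label{equation:complex}
      \RHom(\cE,\cE)=\Bigl[\End_k(I)\to\bigoplus_y\Hom_k(K_y,N_y)\Bigr]
    \end{equation}
    in degrees~$0$ and~$1$.

    Apply~$-\otimes_AZ$ to this complex, for a left module~$Z$. An element of the kernel is a $k$-linear map~$\theta\colon A^{\oplus\nu}\to Z^{\oplus\nu}$, and it satisfies~$\theta(vA)\subset vZ$ for all~$v$ in~\eqref{equation:vectors}. The first set of vectors forces~$\theta$ to be diagonal, the second forces all diagonal entries to equal one map~$\theta_1\colon A\to Z$, and the third forces~$\theta_1$ to be $A$-linear. So the kernel is the image of~$A\otimes_AZ$. Taking~$Z=A$ gives~$\End(\cE)=A$, and hence~$\HH^0(\Lambda)=A$. Now~\eqref{equation:complex}, augmented by~$A$, is a projective resolution of the right module~$\overline{M}$, and we have shown that~$\Tor_1^A(\overline{M},Z)=0$ for all~$Z$. Thus~$\overline{M}$ is a projective right module.

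    The sheaf~$\sHom_C(\cF_C,\cQ_C)=\cQ_C(-b-1)\otimes K_C^\vee$ has no sections, and its~$\HH^1$ is a projective right module. We show in step~2 that~$\HH^2(\Lambda)=0$. The long exact sequence of~\eqref{equation:lambda} then shows that~$M\to\overline{M}$ is injective and splits as a map of right modules.

    \emph{Step 2: $M$ is a $1$-cosyzygy.} For~$y\in C^0$ write~$K_y=K_C\oplus K'$. Near~$R_y$ the sheaf~$\Lambda$ differs from~$\sEnd(\cE)$ only in the blocks from~$K_C$ to~$K'$ and from~$K_C$ to~$N_y$. These become sums of copies of~$\cO(-C)$ and~$\cO(-C-R_y)$, both of which have derived direct image~$\cO(-C^0)$. So~$\RR\rho_*\Lambda$ is the sheaf of $\End_k(I)$-valued functions which preserve~$K_C$ along each~$C^0$ and~$K_y$ at each~$y$.

    Let~$\mathfrak{p}\subset\End_k(I)$ be the stabiliser of all~$K_C$. As~$I=\bigoplus_CK_C\oplus A^\vee$, the bimodule~$\mathfrak{p}=\bigoplus_C\End_k(K_C)\oplus\Hom_k(A^\vee,I)$ is standard. The conditions along the curves alone define the sheaf
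    \begin{equation}
      (\mathfrak{p}\otimes\cO)\oplus\bigoplus_C\Hom_k(K_C,I/K_C)\otimes\cO(-C^0),
    \end{equation}
    and~$\cO(-C^0)$ has no cohomology. Put~$\overline{K}_y=K_y/K_C$ if~$y\in C^0$, and~$\overline{K}_y=K_y$ if~$y$ is on none of the curves. The remaining condition at~$y$ is the vanishing of a surjection from this sheaf onto~$\Hom_k(\overline{K}_y,N_y)$. Hence~$\HH^2(\Lambda)=0$, and there is an exact sequence
    \begin{equation}
      \label{equation:first-cosyzygy}
      0\to A\to\mathfrak{p}\to\bigoplus_y\Hom_k(\overline{K}_y,N_y)\to M\to 0.
    \end{equation}
    As a right module~$M$ is a summand of~$\overline{M}$, so~$M$ is a $1$-cosyzygy.

    \emph{Step 3: the class of~$M$.} We compute~$[M]$ from~\eqref{equation:first-cosyzygy}. Let~$\sum\beta_{ij}\epsilon_{ij}$ be the contribution of~$A$, of~$\mathfrak{p}$ and of the points of types~\ref{type-a} and~\ref{type-b}. A point of type~\ref{type-c} with~$N_y=I_j$ contributes~$\nu\sum_i\epsilon_{ij}-\epsilon_{jj}$, minus~$a\epsilon_{ij}$ if it lies on~$C^0_{i,a}$. So
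    \begin{equation}
      [M]=\nu T\epsilon+\sum_{i,j}(\beta_{ij}-T\delta_{ij}-c_{i,1,j}-wc_{i,w,j})\epsilon_{ij}.
    \end{equation}
    For large~$T$, division with remainder gives non-negative integers with
    \begin{equation}
      c_{i,1,j}+wc_{i,w,j}=\beta_{ij}-T\delta_{ij}+2T,\qquad c_{i,1,j}<w.
    \end{equation}
    Since~$w=3n$, for each~$j$ we have~$\sum_{i,a}c_{i,a,j}\leq 2T/3+O(1)$. This is at most~$T$ for large~$T$, so these numbers can be used in~\ref{type-c}. We get~$[M]=wT\epsilon$. As~$u$ and~$\rk\cE$ do not depend on~$T$, condition~\ref{A2} holds for large~$T$. From now on the points are fixed.

    \emph{Step 4: positivity.} The bundle~$\cE^\vee$ is an extension of copies of the~$\cO_{R_y}(-1)$ by copies of~$\cH^{-1}$, so~$\RHom(\cE,\cO_S)=0$.

    Suppose that a vector bundle~$\cZ$ on~$S$ is globally generated on each component of each fibre of~$q$. A fibre is a~$\PP^1$ or a transverse union of two, so on each fibre~$\cZ$ is globally generated and has no~$\HH^1$. By base change~$\mathrm{R}^1q_*\cZ=0$ and~$q^*q_*\cZ\to\cZ$ is surjective, so~$\cZ\otimes q^*\cO(t)$ is positive for~$t\gg 0$. Increasing~$b$ amounts to such a twist. On every fibre component, the bundles~$\cE$ and~$\cH(-R_y)$ are sums of copies of~$\cO$ and~$\cO(1)$. So they are positive for~$b\gg 0$.

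    The bundle~$\cQ_C^\vee(b)$ is independent of~$b$, globally generated and of rank at least~$2$. So a general section defines a surjection~$\lambda_C\colon\cE\to\cO_C(b)$. We check that the criterion applies to its kernel. There is nothing to check on a fibre component~$\Gamma$ which misses~$C$. Otherwise~$\Gamma$ meets~$C$ transversally in one point~$z$. Let~$U_z\subset\cE_z$ be the fibre of the sum of the summands~$\cO(1)$ of~$\cE|_\Gamma$. Then~$(\ker\lambda_C)|_\Gamma$ is globally generated as soon as~$\lambda_C(U_z)\neq 0$. For a smooth fibre this holds because~$U_z=\cE_z$. For the finitely many other components it holds for general~$\lambda_C$, provided that~$U_z\not\subset(\cF_C)_z$. If~$\Gamma$ is the strict transform of the fibre through~$y\notin C^0$, then~$U_z=K_y$ and we use~\eqref{equation:position}. If~$\Gamma=R_y$ with~$y\in C^0$, then~$U_z$ is the fibre of the second summand in~\eqref{equation:local}, whereas~$(\cF_C)_z$ lies in the first. We now fix~$b$ so that~$\cE$, all~$\cH(-R_y)$ and all~$\ker\lambda_C$ are positive.

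    \emph{Step 5: the bundles~$\cG_i$.} Let~$\alpha$ run through the points attached to the vectors~$v_le_i$, and put~$\cH_\alpha=\cH(-R_\alpha)$. Then~$I=\bigoplus_\alpha N_\alpha$, and
    \begin{equation}
      \cE\subset\bigoplus_\alpha N_\alpha\otimes\cH_\alpha\subset I\otimes\cH.
    \end{equation}
    The computation of step~1 gives~$\RHom(\cE,\cH_\alpha)=N_\alpha^\vee$, an indecomposable projective right module in degree~$0$. By Serre duality,
    \begin{equation}
      \begin{aligned}
        \Ext^2(\cO_{R_y},\cE)&=\Hom(\cE,\cO_{R_y}(-1))^\vee=0,\\
        \Ext^2(\cH_\alpha,\cE)&=\Hom(\cE,\cH_\alpha\otimes\omega_S)^\vee=0,
      \end{aligned}
    \end{equation}
    where the second vanishing is seen on a general fibre of~$q$.

    By the first vanishing, every class in~$\Ext^1(\cE,e_i\cE)=e_i\overline{M}$ extends to~$I\otimes\cH$, and so to~$\bigoplus N_\alpha\otimes\cH_\alpha$. Thus the projective right module~$e_i\overline{M}$ is the sum of the images of the maps~$\xi\circ-\colon\Hom(\cE,\cH_\alpha)\to e_i\overline{M}$, for~$\xi\in\Ext^1(\cH_\alpha,e_i\cE)$. Choose finitely many of these maps whose direct sum is bijective modulo the radical, and hence bijective. The corresponding classes~$\xi$ define an extension
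    \begin{equation}
      0\to e_i\cE\to\cG_i\to\bigoplus_t\cH_{\alpha_t}\to 0.
    \end{equation}
    By construction~$\Ext^\bullet(\cE,\cG_i)=\Hom(\cE,e_i\cE)=e_iA$, with generator~$g_i\colon\cE\to e_i\cE\to\cG_i$. By the second vanishing, $\Ext^1(\cG_i,\cE)$ surjects onto~$\Ext^1(e_i\cE,\cE)=\overline{M}e_i$. This is~\ref{A4}. Finally, $\cG_i$ is an extension of positive bundles, and~$\cG_i|_C$ is an iterated extension of line bundles of degree at most~$b+1$. This completes~\ref{A3} and~\ref{A5}.
  \end{proof}
\end{proposition}

\subsection{Raising the level}
\label{section:step}
Fix an approximation of level~$m$ and put~$s=\mu$. Fix also a projective right module~$W$ and right linear maps~$\psi_1,\dotsc,\psi_s\colon\overline{M}\to W$ whose sum~$\Psi\colon\overline{M}^{\oplus s}\to W$ is surjective. We first realise these maps by a vector bundle on~$Y$, and then by a line bundle in one dimension more.

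\begin{lemma}
  \label{lemma:bundle}
  There is an extension
  \begin{equation}
    0\to\cE^{\oplus s}\xrightarrow{(\iota_1,\dotsc,\iota_s)}\cV\to\cG\to 0,
  \end{equation}
  with~$\cG$ a sum of copies of the~$\cG_i$, which has the following properties. The~$\iota_l$ form a basis of~$\Hom(\cE,\cV)$, we have~$\Ext^m(\cE,\cV)=W$ with~$\iota_l\circ-=\psi_l$, and~$\Ext^j(\cE,\cV)=0$ for~$j\neq 0,m$.

  \begin{proof}
    The right module~$\ker\Psi$ is projective. Write it as~$\bigoplus_tz_tA$, where~$z_t\in\overline{M}^{\oplus s}e_{i(t)}$ and~$e_{i(t)}A\to z_tA$ is bijective. By~\ref{A4} we have~$z_t=\xi_t\circ g_{i(t)}$ for some~$\xi_t\in\Ext^1(\cG_{i(t)},\cE^{\oplus s})$. Take the extension of~$\cG=\bigoplus_t\cG_{i(t)}$ given by the~$\xi_t$. Its connecting map sends~$\Ext^\bullet(\cE,\cG)$ isomorphically onto~$\ker\Psi$, and the long exact sequence gives the result.
  \end{proof}
\end{lemma}

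\begin{lemma}
  \label{lemma:geometry}
  There are a smooth projective rational variety~$Y'$ of dimension~$m+2$, a morphism~$\pi\colon Y'\to Y$ with~$\RR\pi_*\cO_{Y'}=\cO_Y$, an $A$-bundle~$\tE$ which is a subsheaf of~$\pi^*\cE$, a line bundle~$\cL$ and maps~$\varphi_1,\dotsc,\varphi_s\colon\tE\to\cL$, such that the following hold.
  \begin{enumerate}[label=(B\arabic*)]
    \item\label{B1} For every vector bundle~$\cZ$ on~$Y$ we have~$\RHom(\tE,\pi^*\cZ)=\RHom(\cE,\cZ)$ and~$\RHom(\cL,\pi^*\cZ)=0$. Also~$\RHom(\cL,\tE)=0$.
    \item\label{B2} We have~$\Ext^\bullet(\tE,\tE)=\HH^\bullet(\Lambda)$ and~$\Ext^\bullet(\tE,\cL)=\Ext^\bullet(\cE,\cV)$, compatibly with the actions of~$A$. Composition with~$\varphi_l$ corresponds to composition with~$\iota_l$.
    \item\label{B3} $\cL$ is positive, and~$\HH^j(\tE)=0$ for~$j\geq 2$.
    \item\label{B4} The map~$(\varphi_l)_l\colon\tE\to\cL^{\oplus s}$ is fibrewise injective.
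    \item\label{B5} Every element of~$\Ext^m(\tE,\cL)e_i$ factors through~$\pi^*g_i\colon\tE\to\pi^*\cG_i[m-1]$.
  \end{enumerate}

  \begin{proof}
    Without marked curves~$Y'$ is the linear section of~$\PP(\cV)$ from lemma~\ref{lemma:section}, with~$\tE=\pi^*\cE$ and~$\cL=\cO(1)$. In that case one should read~$\cK=\cV$ and~$D=0$ below.

    \emph{Step 1: the bundle~$\cK$.} Divide the indices~$1,\dotsc,s$ into three groups, of sizes~$u$, $\rk\cE$ and~$s'$. By~\ref{A2} we have~$s'\geq\rk\cE+m+2$. For each marked curve we define maps~$\lambda_{C,l}\colon\cE\to\cO_C(b)$. Any such map kills~$\cF_C$, by degree.
    \begin{itemize}
      \item The first group has one index for each marked curve. We take~$\lambda_{C,l}=\lambda_C$ for the index of~$C$, and~$0$ for the others.
      \item On the second group we choose maps which together give a fibrewise injection~$\cQ_C\to\cO_C(b)^{\oplus\rk\cE}$. This is possible because~$\cQ_C^\vee(b)$ is a globally generated bundle of rank less than~$\rk\cE$ on a curve.
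      \item On the third group we take~$0$.
    \end{itemize}
    By~\ref{A5} the resulting surjection~$\cE^{\oplus s}\to\bigoplus_C\cO_C(b)$ extends to~$\cV$. Let~$\cK\subset\cV$ be the kernel of an extension. It is a vector bundle of rank~$r=\rk\cV$. It is positive, being an extension of~$\cV/\cE^{\oplus u}$ by~$\bigoplus_C\ker\lambda_C$.

    The third group gives a subbundle~$\cE^{\oplus s'}\subset\cK$, and hence a map~$\cE\to\cO(1)^{\oplus s'}$ on~$\PP(\cK)$. Let~$\Sigma$ be the locus where it is not fibrewise injective. For each~$y\in Y$ the map~$\cK_y^\vee\to\Hom_k(\cE_y,k^{s'})$ is surjective. So~$\Sigma$ has codimension at least~$s'-\rk\cE+1>m+2$.

    \emph{Step 2: the variety.} Choose~$r-2$ general sections of~$\cK$. By lemma~\ref{lemma:section} their zero locus in~$\PP(\cK)$ misses~$\Sigma$. Let~$p\colon P\to Y$ be their zero locus in~$\PP(\cV)$. We claim that~$P$ is a smooth rational variety of dimension~$m+2$ satisfying~\eqref{equation:pushforward}. If~$u=0$ this is lemma~\ref{lemma:section}. If~$u>0$ then~$Y$ is a surface. The sections of~$\cK$ span~$\cV_y$ off the marked curves, and a hyperplane in~$\cV_y$ on them. So linear dependence of~$r-2$ sections in~$\cV_y$ is a condition of codimension~$3$, respectively~$2$. Therefore~$\cV/\cO^{\oplus r-2}$ is locally free of rank~$2$, and~$P$ is the associated $\PP^1$-bundle. This proves the claim.

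    The quotient~$\cO_C(b)$ of~$\cV/\cO^{\oplus r-2}$ defines a lift~$C'\subset P$ of~$C$, with~$\cO(1)|_{C'}=\cO_C(b)$. Let~$\sigma\colon Y'\to P$ be the blow-up of these disjoint curves, with exceptional divisor~$D=\sum_CD_C$. Put~$\pi=p\sigma$ and
    \begin{equation}
      \cL=\sigma^*\cO(1)\otimes\cO(-D),\qquad\tE=\ker\Bigl(\pi^*\cE\to\bigoplus_C\cQ_C|_{D_C}\Bigr),
    \end{equation}
    where~$|_{D_C}$ denotes pullback along~$D_C\to C$. Because the marked curves are disjoint, the image of~$p^*\cK\to\cO(1)$ is the twist of the ideal sheaf of~$\bigcup C'$. So~$\cL$ is a quotient of~$\pi^*\cK$. The resulting morphism~$Y'\to\PP(\cK)$ lands in the zero locus of the chosen sections, and thus misses~$\Sigma$.

    Locally along~$D_C$, split~$\pi^*\cE=\cF\oplus\cQ$ with~$\cF$ extending~$\cF_C|_{D_C}$. Then
    \begin{equation}
      \label{equation:modification}
      \tE=\cF\oplus\cQ(-D).
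    \end{equation}
    A fibre of~$\tE$ on~$D_C$ is an extension of a fibre of~$\cF_C$ by one of~$\cQ_C$, so~$\tE$ is an $A$-bundle. The map~$\pi^*\cE\to\sigma^*\cO(1)$ induced by~$\iota_l$ restricts on~$D_C$ to~$\lambda_{C,l}$, which kills~$\cF_C$. It therefore induces~$\varphi_l\colon\tE\to\cL$.

    \emph{Step 3: cohomology.} Call a sheaf \emph{negligible} if it is the tensor product of~$\cO_D(D)$ with a bundle pulled back from~$\bigcup C'$. Negligible sheaves are killed by~$\RR\sigma_*$. By~\eqref{equation:modification} the inclusions
    \begin{equation}
      \pi^*\cE^\vee\subset\tE^\vee,\qquad\cO\subset\cO(D),\qquad\pi^*\cE\subset\tE(D)
    \end{equation}
    have negligible cokernels. Together with~\eqref{equation:pushforward}, these give the three statements of~\ref{B1}, in order.

    Let~$\widetilde{\Lambda}$ be the kernel of~$\pi^*\sEnd(\cE)\to\bigoplus_C\sHom_C(\cF_C,\cQ_C)|_{D_C}$. Then~$\RR\pi_*\widetilde{\Lambda}=\Lambda$, and by~\eqref{equation:modification} it is a subsheaf of~$\sEnd(\tE)$ with negligible cokernel. This gives the first identification in~\ref{B2}. Similarly there is an exact sequence
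    \begin{equation}
      0\to\sHom(\tE,\cL)\to\sHom(\pi^*\cE,\sigma^*\cO(1))\to\bigoplus_C\cF_C^\vee(b)|_{D_C}\to 0.
    \end{equation}
    Its last term has no cohomology, as~$\cF_C^\vee(b)$ is a sum of copies of~$\cO_C(-1)$. Using~\eqref{equation:pushforward} and~$\RHom(\cE,\cO_Y)=0$, we obtain
    \begin{equation}
      \RHom(\tE,\cL)=\RHom(\cE,\cV/\cO^{\oplus r-2})=\RHom(\cE,\cV).
    \end{equation}
    The inclusions of sheaves used here are the identity away from~$D$. So they are compatible with the actions of~$A$ and with composition, and~\ref{B2} follows.

    The line bundle~$\cL$ is a quotient of~$\pi^*\cK$, and~$\RR\pi_*\cL=\cK/\cO^{\oplus r-2}$. So it is positive. The bundles~$\cQ_C$ are globally generated, so they have no~$\HH^1$, and the definition of~$\tE$ gives the rest of~\ref{B3}.

    \emph{Step 4: conditions~\ref{B4} and~\ref{B5}.} For~$l$ in the third group, $\varphi_l$ factors as~$\tE\to\pi^*\cE\to\pi^*\cK\to\cL$. As the image of~$Y'$ misses~$\Sigma$, a vector in a fibre of~$\tE$ which is killed by these maps is killed by~$\tE\to\pi^*\cE$. Away from~$D$ it is then zero, and on~$D_C$ it lies in the fibre of~$\cQ(-D)$. There~$\varphi_l$ is the twist of~$\lambda_{C,l}$ by~$\cO(-D)$, and the maps of the second group are jointly injective. This is~\ref{B4}.

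    By~\ref{A4} and the surjectivity of~$\Psi$, every element of~$\Ext^m(\cE,\cV)e_i$ equals~$\xi\circ g_i$ for some~$\xi\in\Ext^1(\cG_i,\cV)$. By~\ref{A5} the class~$\xi$ lifts to~$\Ext^1(\cG_i,\cK)$. Pulling back the lift and composing with~$\pi^*\cK\to\cL$ gives~\ref{B5}.
  \end{proof}
\end{lemma}

\begin{proposition}
  \label{proposition:step}
  Assume in addition that
  \begin{equation}
    \gamma=(\widehat{\psi}_l|_M)_l\colon M\to(A^\vee\otimes W)^{\oplus s}
  \end{equation}
  is a split monomorphism of right modules. Then~$Y'$ carries an $A$-bundle~$\cE'$ of rank~$s\dim_kA-\rk\cE$ with
  \begin{equation}
    \Ext^{m+1}(\cE',\cE')\cong\coker\gamma,
  \end{equation}
  such that~$\cE'$ and the~$\pi^*\cG_i$ satisfy~\ref{A1}, \ref{A3} and~\ref{A4} in level~$m+1$, without marked curves.

  \begin{proof}
    By lemma~\ref{lemma:bundle} and by~\ref{B1}, \ref{B2} and~\ref{B4}, we can apply lemma~\ref{lemma:cone} to~$\tE$, $\cL$ and the~$\varphi_l$. We get an $A$-bundle~$\cE'=(J\otimes\cL)/\tE$ with the stated rank and the stated~$\Ext^{m+1}$. It satisfies~\ref{A1} because~$\coker\gamma$ is a projective right module.

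    By~\ref{B3} the bundle~$\cE'$ is positive, and the~$\pi^*\cG_i$ are positive because~$\RR\pi_*\cO=\cO$. By~\ref{B1}, composition with~$\delta$ gives isomorphisms of right modules
    \begin{equation}
      \Ext^j(\cE,\cZ)\cong\Ext^{j+1}(\cE',\pi^*\cZ).
    \end{equation}
    Taking~$\cZ=\cO_Y$ completes~\ref{A3}. Taking~$\cZ=\cG_i$ gives the first part of~\ref{A4}, with~$g_i'=\pi^*g_i\circ\delta$. By lemma~\ref{lemma:cone}, every element of~$\Ext^{m+1}(\cE',\cE')e_i$ is of the form~$\mathrm{pr}\circ h\circ\delta$ with~$h\in J\otimes\Ext^m(\tE,\cL)e_i$. By~\ref{B5} it factors through~$g_i'$, which is the second part.
  \end{proof}
\end{proposition}

We can now prove the main theorem. The algebra is no longer assumed to be basic.

\begin{theorem}
  \label{theorem:main}
  Let~$d\geq 2$ and let~$A$ be a finite-dimensional algebra of global dimension at most~$d$. There are a smooth projective rational variety~$X$ of dimension~$d+1$ and an $A$-bundle~$\cE$ on~$X$ with
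  \begin{equation}
    \End(\cE)=A,\qquad\Ext^j(\cE,\cE)=0\text{ for }j>0.
  \end{equation}
  The functor~$\cE^\vee\otimes_A-$ is exact, sends modules to vector bundles, and induces an admissible embedding~$\Db(\catmod/A)\hookrightarrow\Db(\coh/X)$.

  \begin{proof}
    The statement is invariant under Morita equivalence, so we may take~$A$ basic. We first show that there are approximations of every level. Level~$1$ is proposition~\ref{proposition:surface}.

    Given an approximation of level~$m$, choose a right linear retraction~$\tau\colon\overline{M}\to M$. Let~$W$ be~$M$ considered as a right module, and take~$\psi_1=\tau$ and~$\psi_l=0$ for~$l\geq 2$. Evaluating the first component of~$\gamma$ at~$1$ gives the identity of~$M$, so proposition~\ref{proposition:step} applies. It remains to check~\ref{A2} for~$M'=\coker\gamma$. The bimodule~$A^\vee\otimes W$ is standard, so~$M'$ is an $(m+1)$-cosyzygy. Put~$\ell=\dim_kA$. The class of~$W$ is~$\mu\ell[A]$, so~$[M']=\mu'\epsilon$ with~$\mu'=\mu(\mu\ell-1)$. Since~$\mu\geq m+4$ and~$\rk\cE'\leq\mu\ell-1$, we have
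    \begin{equation}
      \mu'\geq 2(\mu\ell-1)+(\mu-2)(\mu-1)\geq 2\rk\cE'+m+3.
    \end{equation}

    Now take an approximation of level~$d-1$, on a variety of dimension~$d$. By lemma~\ref{lemma:cosyzygy} we can identify~$M$ with~$(A^\vee\otimes A)^{\oplus\mu}$. This time we take~$W=A$, and we let~$\psi_l$ be the composition of~$\tau$, the projection to the $l$th summand and evaluation at~$1$. Then~$\gamma$ is the identity. So proposition~\ref{proposition:step} gives the required $A$-bundle, on a rational variety~$X$ of dimension~$d+1$.

    The fibres of~$\cE^\vee$ are projective right modules. Applying~$\cE^\vee\otimes_A-$ to a finite projective resolution of a module therefore gives a complex of vector bundles which is fibrewise exact outside degree~$0$. So the functor is exact and takes values in vector bundles. The derived functor is bijective on~$\Ext^\bullet_A(A,A)$, and~$A$ generates~$\Db(\catmod/A)$, so it is fully faithful. It is admissible because~$\Db(\catmod/A)$ is saturated~\cite{bondal-vandenbergh}.
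  \end{proof}
\end{theorem}

\section{Applications and lower bounds}
\label{section:applications}
For surfaces, it is asked in~\cite[\S4]{belmans-raedschelders} which shapes the quiver of an embedded hereditary algebra can have. For threefolds there is no restriction, and the variety is explicit.

\begin{corollary}
  \label{corollary:threefold}
  Let~$A$ have global dimension at most~$2$, for instance the path algebra of an acyclic quiver. Then~$\Db(\catmod/A)$ embeds admissibly in the derived category of a rational threefold with a full exceptional collection.

  \begin{proof}
    For~$d=2$ the variety of theorem~\ref{theorem:main} is a $\PP^1$-bundle over a blow-up of~$\PP^1\times\PP^1$, blown up along~$2n$ disjoint smooth rational curves. It has a full exceptional collection by the projective bundle and blow-up formulas~\cite{orlov-blowup}.
  \end{proof}
\end{corollary}

\begin{corollary}
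  \label{corollary:directed}
  A basic algebra whose quiver has~$n\geq 3$ vertices and no oriented cycles is the endomorphism algebra of a strong exceptional collection of vector bundles on a smooth projective rational variety of dimension~$n$.

  \begin{proof}
    The global dimension is at most~$n-1$. Take the bundles~$e_i\cE$, suitably ordered.
  \end{proof}
\end{corollary}

For a graded coherent algebra~$R$, let~$\mathrm{qgr}/R$ be the category of finitely presented graded right modules modulo the finite-dimensional ones.

\begin{corollary}
  Let~$R$ be a graded coherent Artin--Schelter regular algebra of global dimension~$d+1\geq 3$. Then the derived category~$\Db(\mathrm{qgr}/R)$ of the associated noncommutative projective $d$-space embeds admissibly in that of a smooth projective rational variety of dimension~$d+1$.

  \begin{proof}
    By Minamoto--Mori \cite[theorems~4.12 and~4.14]{minamoto-mori}, this is the derived category of a finite-dimensional algebra of global dimension~$d$.
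  \end{proof}
\end{corollary}

\begin{remark}
  An arbitrary finite-dimensional algebra~$B$ is of the form~$eAe$, where the global dimension of~$A$ is the representation dimension~$\varrho$ of~$B$, which is finite by Iyama~\cite{iyama}. So~$B$ is the endomorphism algebra of the bundle~$e\cE$, which has no higher self-extensions and lives on a rational variety of dimension~$\max(3,\varrho+1)$.
\end{remark}

We now turn to lower bounds. Let~$B_d$ be the Beilinson algebra. It has global dimension~$d$, and there is an equivalence~$\Db(\catmod/B_d)\cong\Db(\coh/\PP^d)$ under which skyscraper sheaves correspond to modules~\cite{beilinson}. The following shows that~$d+1$ cannot be lowered in theorem~\ref{theorem:introduction}. The trace argument is modelled on the isotropy of the global nilpotent cone~\cite{laumon}.

\begin{proposition}
  \label{proposition:optimal}
  Let~$X$ be a smooth projective variety of Kodaira dimension~$-\infty$, and let~$d\geq 1$. If there is a fully faithful functor~$\Db(\catmod/B_d)\to\Db(\coh/X)$ which sends modules to vector bundles, then~$\dim X\geq d+1$.

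  \begin{proof}
    By Orlov's representability theorem~\cite{orlov-k3}, the fully faithful functor from~$\Db(\coh/\PP^d)$ has a Fourier--Mukai kernel~$\cP$ on~$\PP^d\times X$. The images~$\cP_z$ of the skyscrapers~$k_z$ are vector bundles, so~$\cP$ is a vector bundle. From~$\Ext^d(\cP_z,\cP_z)=\Ext^d(k_z,k_z)=k$ we get~$\dim X\geq d$. Suppose that~$\dim X=d$.

    By Serre duality~$\Hom(\cP_z,\cP_z\otimes\omega_X)=k$ for all~$z$. So over a non-empty affine open~$U\subset\PP^d$ there is a map~$\theta\colon\cP\to\cP\otimes\omega_X$ with all~$\theta_z\neq 0$. The coefficients of its characteristic polynomial lie in the spaces~$\cO(U)\otimes\HH^0(X,\omega_X^{\otimes j})$ with~$j>0$, which vanish. Hence~$\theta$ is nilpotent. Filter~$\cP$ by the kernels of the powers of~$\theta$, and shrink~$U$ until the graded pieces are flat over it.

    Fix~$z\in U$. The space~$\Ext^d(k_z,k_z)$ is spanned by a product of~$d$ classes in~$\Ext^1(k_z,k_z)$, each given by a subscheme of length two. Their images are the self-extensions of~$\cP_z$ obtained by restricting~$\cP$ to these subschemes. By flatness they are exact on each step of the filtration. So their product~$\xi$, which spans~$\Ext^d(\cP_z,\cP_z)$, lifts to the filtered derived category. The map~$\theta_z$ is filtered and vanishes on the graded pieces. The trace of a filtered morphism is the sum of the traces on the graded pieces \cite[V.3.7]{illusie}, so~$\operatorname{tr}(\theta_z\circ\xi)=0$ in~$\HH^d(X,\omega_X)$. This contradicts the non-degeneracy of the Serre pairing.
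  \end{proof}
\end{proposition}

Let~$N(d)$ be the least integer such that every algebra of global dimension at most~$d$ has an embedding~\eqref{equation:embedding} with~$\dim X\leq N(d)$, with no further condition on~$X$ or on the functor.

\begin{corollary}
  We have~$N(1)=N(2)=3$, and~$d\leq N(d)\leq d+1$ for~$d\geq 3$.

  \begin{proof}
    The upper bounds are theorem~\ref{theorem:main}. The algebra~$k\mathsf{A}_4$ has~$\rk\chi^-=4$, so it does not embed in a surface \cite[theorem~1.1]{belmans-raedschelders}. Taking products with~$\PP^1$ shows that it does not embed in lower dimension either. By Olander~\cite{olander}, a fully faithful functor between the derived categories of smooth proper varieties forces the dimension of the source to be at most that of the target. Applied to~$B_d$ this gives~$N(d)\geq d$.
  \end{proof}
\end{corollary}

The following questions remain.
\begin{enumerate}[label=(Q\arabic*)]
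  \item Is~$N(d)=d+1$ for all~$d\geq 3$? It would suffice to show that a variety of dimension~$d$ cannot contain two completely orthogonal copies of~$\Db(\coh/\PP^d)$.
  \item Can the variety in theorem~\ref{theorem:main} be chosen with a full exceptional collection for every~$d$, as in corollary~\ref{corollary:threefold}?
  \item Does every enhanced triangulated category with a full exceptional collection of length~$n\geq 3$, not necessarily strong, embed in a variety of dimension~$n$, as in corollary~\ref{corollary:directed}?
\end{enumerate}

\end{document}
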